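# Exact contraction rates for Dirichlet mixtures of normals, and a location–scale mixture that beats them

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shen, Tokdar and Ghosal bounded the posterior contraction rate of the Dirichlet location mixture of normals at β-smooth densities on $\mathbb R^d$ with exponential tails. We determine this rate exactly, including the power of $\log n$, by proving a sharper upper bound and a matching lower bound. In particular, the usual inverse-gamma prior on the variance is polynomially suboptimal when $d=1$. For polynomial tails we find the exact power of $n$, which is worse than minimax. Finally, we show that an ordinary Dirichlet location–scale mixture with a heavy-tailed base measure contracts adaptively at the rate $(\log n/n)^{\beta/(2\beta+d)}$. This holds in every dimension, and it needs only a moment condition of order greater than $2\beta$ in place of exponential tails.

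## 1. Previous results

Let $\phi_\Sigma$ be the $N(0,\Sigma)$ density. Consider the prior $p=\int\phi_\Sigma(\cdot-z)\,dF(z)$, where $F$ is a Dirichlet process and $\Sigma\sim G$. Let the true density be locally β-Hölder, with tails $O(e^{-c|x|^\tau})$. Extending the univariate work of Kruijer, Rousseau and van der Vaart [7], Shen, Tokdar and Ghosal [11, Theorem 1] give the Hellinger contraction rate

$$
\Big(\frac{(\log n)^{\nu'}}{n}\Big)^{\beta/(2\beta+d^*)},\qquad \nu'>1+\frac{d^*}{\tau}+d^*+\frac{d^*}{\beta},\qquad d^*=\max(d,\kappa). \tag{1}
$$

Here κ describes $G$ near zero, and $\kappa=2$ for the inverse-Wishart law. See also [6, Theorem 9.9]. To our knowledge, (1) is still the best general multivariate result for this prior, and no lower bound beyond the minimax rate $n^{-\beta/(2\beta+d)}$ is known. Bochkina and Rousseau [2] point out that it is unclear whether exponential tails are necessary.

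For location–scale mixtures, in which each component has its own covariance, Canale and De Blasi [3] obtained the slower rate $n^{-\beta/(2\beta+d+\kappa)}$ up to logarithms, under sub-Gaussian tails. They left heavy tails open. Near-minimax rates are known for modified location–scale priors whose components share scales: see Naulet and Rousseau [9] for univariate regression with signed weights, and Berenfeld, Rosa and Rousseau [1] for densities near a manifold. The paper [9] records the conjecture that location–scale mixtures outperform location mixtures under heavy tails, and notes the lack of lower bounds.

## 2. Setting and new results

Write $\langle x\rangle=(1+|x|^2)^{1/2}$, $\phi_\sigma=\phi_{\sigma^2I}$ and $d_H^2(f,g)=\int(\sqrt f-\sqrt g)^2$. Matrix norms are spectral norms. Fix $\beta>0$, let $m$ be the largest integer strictly less than β, and put $\beta_1=\min(\beta,1)$. Positive constants $c,C$ may change from one occurrence to the next. They never depend on $n$ or on the particular density in the class considered.

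### 2.1 Classes of densities

A measurable function $M\ge1$ is an *envelope* of a function $f\ge 0$ if the following holds. Whenever $f(x)>0$, there is a polynomial $T_x(y)=1+\sum_{1\le|k|\le m}a_k y^k$, with $|a_k|\le M(x)^{|k|}$, such that

$$
\Big|\frac{f(x+y)}{f(x)}-T_x(y)\Big|\le (M(x)|y|)^\beta\qquad\text{for } |y|\le 1/M(x). \tag{2}
$$

Multiplying two such expansions and discarding the terms of degree above $m$ gives the *product rule*: if $f_1,f_2$ have envelopes $M_1,M_2$, then $f_1f_2$ has envelope $C\max(M_1,M_2)$.

Fix $q>2\beta$ and $B\ge1$. Let $\mathcal S$ be the set of densities $f\le B$ having an envelope with $\int fM^q\le B$. We use three subclasses of $\mathcal S$:

- $\mathcal E_\tau$, on which $P_f(|X|>r)\le Be^{-r^\tau/B}$ for all $r>0$;
- $\mathcal P_\mu$, on which $P_f(|X|>r)\le Br^{-\mu}$ for all $r>0$;
- $\mathcal W$, on which $\int f(x)\{\langle x\rangle M(x)\}^q\,dx\le B$.

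Every density satisfying the hypotheses of [11, Theorem 1] lies in $\mathcal E_\tau$ for some $q>2\beta$ and $B$. Indeed, let $L$ be the local Hölder constant used there. Taylor's formula gives the envelope

$$
M=C\max\Big\{1,\ (L/f)^{1/\beta},\ \max_{1\le|k|\le m}(|D^kf|/f)^{1/|k|}\Big\},
$$

and the integrability hypothesis of [11] says that $\int fM^{q}<\infty$ for some $q>2\beta$. Moreover, by Hölder's inequality, $\mathcal E_\tau\subset\mathcal W$ after slightly decreasing $q$ and increasing $B$.

### 2.2 Priors

Fix $\theta>0$ and a probability measure α on $\mathbb R^d$. We assume, for some $\rho\ge0$:

**(A)** α has a density at least $c\langle z\rangle^{-C}e^{-C|z|^\rho}$, and a finite moment of some positive order.

A Gaussian α has $\rho=2$, and a Student α has $\rho=0$. For a law $G$ on positive definite matrices, put $G[s,t]=G\{sI\preceq\Sigma^{-1}\preceq s(1+t)I\}$.

The **location prior** is the law of $p=\int\phi_\Sigma(\cdot-z)\,dF(z)$, where $F\sim \mathrm{DP}(\theta\alpha)$ and $\Sigma\sim G$ are independent. We assume (A) and, for some $\kappa>0$ and all $x,s\ge1$ and $0<t<1$,

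$$
G(\|\Sigma^{-1}\|>x)\le Ce^{-cx^c},\qquad G(\|\Sigma\|>x)\le Cx^{-c},\qquad G[s,t]\ge ct^Ce^{-Cs^{\kappa/2}}.
$$

These conditions follow from those of [11], except for the lower bound on the density of α. Remark 1 shows that such a bound cannot be omitted. For our lower bounds we also require that ρ and κ are the true exponents:

**(R)** $\alpha(|z|\ge r)\le Ce^{-cr^\rho}$ and $G(\|\Sigma\|\le s^2)\le Ce^{-cs^{-\kappa}}$ for $r\ge1$ and $0<s\le1$.

The inverse-Wishart law satisfies all the conditions on $G$ with $\kappa=2$, by [11, Lemma 1] and its proof. A diagonal Σ with independent inverse-gamma standard deviations satisfies them with $\kappa=1$.

The **location–scale prior** is the law of $p=\int\phi_\Sigma(\cdot-z)\,dF(z,\Sigma)$, where $F\sim\mathrm{DP}(\theta\,\alpha\otimes G)$. We assume (A) with $\rho=0$ and, for all $x\ge1$, $s>0$ and $0<t<1$,

$$
G(\|\Sigma\|+\|\Sigma^{-1}\|>x)\le Cx^{-c},\qquad G[s,t]\ge c\{t/(s+s^{-1})\}^C.
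$$

For example, α may be a Student law and Σ diagonal with independent half-Cauchy standard deviations.

Neither prior depends on $n$, on β or on the tails of the true density.

### 2.3 Theorems

Let $X^n=(X_1,\dots,X_n)$ be an i.i.d. sample from $f$. The posterior *contracts at rate $\epsilon_n$ on a class $\mathcal C$* if, for some constant $C_*$,

$$
\sup_{f\in\mathcal C}E_f\,\Pi\{d_H(p,f)>C_*\epsilon_n\mid X^n\}\to0. \tag{3}
$$

We call $\delta_n$ a *lower bound on $\mathcal C$* if there are $f_n\in\mathcal C$ with

$$
E_{f_n}\Pi\{\|p-f_n\|_1\le\delta_n\mid X^n\}\to0 .
$$

Since $\|p-f\|_1\le2d_H(p,f)$, both statements apply to both metrics.

**Theorem 1 (exponential tails).** *For the location prior, put*

$$
\nu=\frac d\tau+\max\Big(1,\frac\rho\tau\Big),\qquad
\epsilon_n=\begin{cases}\{(\log n)^{\nu}/n\}^{\beta/(2\beta+d)},&\kappa\le d,\\[3pt] \{n(\log n)^{\kappa/2}\}^{-\beta/(2\beta+\kappa)},&\kappa>d.\end{cases}
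$$

*(a) The posterior contracts at rate $\epsilon_n$ on $\mathcal E_\tau$.*

*(b) If (R) holds and $B$ is large enough, then $c\epsilon_n$ is a lower bound on $\mathcal E_\tau$ for some $c>0$.*

**Theorem 2 (polynomial tails).** *For the location prior and $\mu>2+2\rho/d$, put*

$$
D=\max\Big\{\kappa,\ d+\frac{2\beta(d+\rho)}{\mu}\Big\},\qquad
\epsilon_n=\Big\{\frac{(\log n)^{1+(d+\rho)/\mu}}{n}\Big\}^{\beta/(2\beta+D)}.
$$

*(a) The posterior contracts at rate $\epsilon_n$ on $\mathcal P_\mu$.*

*(b) If (R) holds and $B$ is large enough, then $\epsilon_n(\log n)^{-T}$ is a lower bound on $\mathcal P_\mu$ for some $T<\infty$.*

**Theorem 3 (location–scale mixtures).** *For the location–scale prior, the posterior contracts on $\mathcal W$ at the rate*

$$
\epsilon_n=(\log n/n)^{\beta/(2\beta+d)}.
$$

In Theorems 1(a) and 3 the supremum in (3) is $O(n^{-2})$, so convergence also holds almost surely for each $f$. If β is not an integer, each lower bound holds at a single density that does not depend on $n$.

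These results compare with earlier work as follows.

- For $\kappa\le d$ and $\rho\le\tau$, Theorem 1 removes $d+d/\beta$ from the exponent $\nu'$ in (1), and shows that nothing more can be removed.
- For $d=1$ with an inverse-gamma variance, the exact rate is $(n\log n)^{-\beta/(2\beta+2)}$. Thus $d^*$ in (1) is not an artefact of the proof.
- Theorem 3 covers every density of [11, Theorem 1], and many heavy-tailed ones. Its rate is strictly faster than (1) and than the rates in Theorem 1.
- If $\mu>\max(2\beta,2+2\rho/d)$, the densities used in Theorem 2(b) lie in $\mathcal W$ for $2\beta<q<\mu$. At these densities the location–scale posterior is faster than the location posterior by a power of $n$. This proves the conjecture recorded in [9] for our location–scale priors.

We do not treat location–scale mixtures with an inverse-Wishart base measure, and we do not claim that the logarithm in Theorem 3 is necessary.

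## 3. Approximation with no logarithmic loss

The following lemma achieves error $h^\beta$ with $O(h^{-d})$ components per unit volume. Band-limited deconvolution was used by Scricciolo [10], and was combined with lattice sampling, for signed weights, in [9]. The restriction to a good set follows [7, 11]. The new point is that the bandwidth can be *larger* than the resolution $h$, by a factor of order $\sqrt{\log(1/h)}$, while the weights remain positive.

**Lemma 1.** *Fix $A\ge1$. There are $\lambda,\gamma,h_0,C>0$, depending only on $d,\beta,q,B,A$, with the following property. Let $f\ge0$, not necessarily a density, have an envelope with $\int fM^q\le B$. Let $0<h<h_0$ and $1\le R\le h^{-A}$, and put $\sigma=\lambda h\sqrt{\log(1/h)}$. Then $h\le\sigma\le1/2$, and there are a set $E$ and a function*

$$
g=\sum_{z\in Z}w_z\phi_\sigma(\cdot-z),\qquad w_z>0,\quad Z\subset\{|z|\le2R\},\quad |Z|\le C(R/h)^d,
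$$

*such that $g\ge f/2$ on $E$ and*

$$
\int_{E^c}f\le Ch^{2\beta+\gamma}+\int_{|x|>R}f,\qquad d_H^2(f,g)\le Ch^{2\beta}+C\int_{|x|>R}f .
$$

*Proof.* We write $O(h^\infty)$ for a quantity that is uniformly $O(h^j)$ for every $j$. Note that $\int f\le B$.

**The good set.** Choose $\eta>0$ so that $\gamma:=(1-2\eta)q-2\beta>0$. Put

$$
\lambda^2=\eta\beta_1/2,\qquad \ell=\log(1/h),\qquad r=h^{1-\eta},\qquad A_1=q+dA,
$$

$$
E=\{x:\ |x|\le R,\ f(x)\ge h^{A_1},\ M(x)\le h^{2\eta-1}\}.
$$

Markov's inequality and $R^dh^{A_1}\le h^q$ give the stated bound on $\int_{E^c}f$. By (2),

$$
|f(x+y)-f(x)|\le Ch^{\eta\beta_1}f(x)\qquad(x\in E,\ |y|\le2r). \tag{4}
$$

**Deconvolution.** Let $K$ have a smooth, real, even Fourier transform that is supported in the unit ball and equals 1 near the origin. Define $W$ by $\widehat W(\xi)=\widehat K(\xi)e^{\lambda^2\ell|\xi|^2/2}$. Put $K_h=h^{-d}K(\cdot/h)$ and $W_h=h^{-d}W(\cdot/h)$. Then $W_h*\phi_\sigma=K_h$ and $\int W_h=1$.

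Derivatives of $\widehat W$ of order $j$ are $O(\ell^jh^{-\lambda^2/2})$. Hence $|W(y)|\le C_jh^{-\lambda^2}\langle y\rangle^{-j}$ for every $j$. In particular, the restrictions of $W_h$, $K_h$ and $\phi_\sigma$ to $\{|y|\ge r\}$ are $O(h^\infty)$ in both $L_1$ and $L_\infty$.

Let $U=W_h*f$. For $x\in E$ and $|z-x|\le r$, split the integral

$$
U(z)-f(x)=\int W_h(y)\{f(z-y)-f(x)\}\,dy
$$

at $|y|=r$. By (4), its absolute value is at most $Ch^{\eta\beta_1-\lambda^2}f(x)+O(h^\infty)\{1+f(x)\}$. Since $f(x)\ge h^{A_1}$, for small $h$ we obtain

$$
f(x)/2\le U(z)\le2f(x)\qquad(x\in E,\ |z-x|\le r). \tag{5}
$$

All moments of $K$ of positive order vanish, so $\int K_h(y)T_x(-y)\,dy=1$. The same splitting, now using (2), gives

$$
|K_h*f(x)-f(x)|\le Cf(x)\{hM(x)\}^\beta\qquad(x\in E). \tag{6}
$$

**Sampling.** The transform $\widehat U$ is supported in $\{|\xi|\le1/h\}$, and $\|U\|_\infty\le\|\widehat U\|_1\le Ch^{-d-\lambda^2}$. The function $z\mapsto U(z)\phi_\sigma(x-z)$ is a Schwartz function with integral $K_h*f(x)$. For $|\xi|\ge2/h$, its Fourier transform is bounded by $\|\widehat U\|_1e^{-\sigma^2|\xi|^2/8}$.

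Put $\Delta=c_1h$ with $c_1\le1$. By Poisson summation,

$$
\Big|\Delta^d\sum_{z\in\Delta\mathbb Z^d}U(z)\phi_\sigma(x-z)-K_h*f(x)\Big|
\le Ch^{-d-\lambda^2}\sum_{k\in\mathbb Z^d\setminus\{0\}}h^{\pi^2\lambda^2|k|^2/(2c_1^2)}\le h^{A_1+\beta}, \tag{7}
$$

provided the constant $c_1$ is small enough.

Let $Z$ consist of the points of $\Delta\mathbb Z^d$ at distance less than $r$ from $E$, and put $w_z=\Delta^dU(z)$. These weights are positive by (5), and $Z$ has the stated size and location. For $x\in E$, the lattice points outside $Z$ contribute $O(h^\infty)$ to the sum in (7). Therefore

$$
|g-f|\le Cf\,(hM)^\beta\quad\text{on }E .
$$

Since $hM\le h^{2\eta}$ on $E$, we have $g\ge f/2$ there. Also $\int_E(\sqrt f-\sqrt g)^2\le\int_E(g-f)^2/f\le Ch^{2\beta}$.

**The complement of $E$.** Let $x$ be arbitrary, and let $z\in Z$ satisfy $|x-z|\le r$. Choose $x'\in E$ within distance $r$ of $z$. By (5) and (4), $U(z)\le2f(x')\le4f(x)$. Since $\Delta\le\sigma$, we have $\Delta^d\sum_{z}\phi_\sigma(x-z)\le C$. So these $z$ contribute at most $Cf(x)$ to $g(x)$.

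The terms with $|x-z|>r$ have total integral $O(h^\infty)$, because $\sum_z w_z\le h^{-C}$. Thus $\int_{E^c}(f+g)\le C\int_{E^c}f+O(h^\infty)$, which completes the Hellinger bound. ∎

## 4. From approximation to contraction

Throughout, $\epsilon_n$ is one of the rates in Theorems 1–3, $u_n=n\epsilon_n^2$, and $n$ is large. Thus $n^c\le u_n\le n^{1-c}$.

We use two standard properties of $F\sim\mathrm{DP}(\theta\alpha)$; see [6, Chapter 4].

1. $F=\sum_j\pi_j\delta_{Z_j}$, where $\pi_j=V_j\prod_{i<j}(1-V_i)$, and the variables $V_j\sim\mathrm{Beta}(1,\theta)$ and $Z_j\sim\alpha$ are all independent.
2. If $\alpha(Q)>0$, then $F(\cdot\cap Q)/F(Q)\sim\mathrm{DP}(\theta\alpha|_Q)$.

The variable $-\log\sum_{j>N}\pi_j$ is gamma distributed with shape $N$ and rate θ. Hence, as in [11],

$$
\Pr\Big(\sum_{j>N}\pi_j\ge t\Big)\le\Big\{\frac{e\theta\log(1/t)}{N}\Big\}^N\qquad(0<t<1). \tag{8}
$$

Put $I_n=\int\prod_{i\le n}(p/f)(X_i)\,d\Pi(p)$. For each theorem we shall find $C_0$ such that, uniformly over the class,

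$$
\zeta_n:=P_f(I_n<e^{-C_0u_n})\to0. \tag{9}
$$

For any measurable set $\mathcal A$ of densities and any test φ, Fubini's theorem gives the standard inequality (see [5])

$$
E_f\Pi(\mathcal A\mid X^n)\le\zeta_n+E_f\varphi+e^{C_0u_n}\int_{\mathcal A}E_p(1-\varphi)\,d\Pi(p). \tag{10}
$$

### 4.1 The marginal likelihood

The next lemma avoids the logarithm that is usually lost in passing from Hellinger distance to Kullback–Leibler divergence.

**Lemma 2.** *Let $f\le B$ be a density, and let $g\ge0$ satisfy*

$$
d_H(f,g)\le C\epsilon_n,\qquad P_f(g<f/4)\le C\epsilon_n^2/\log n. \tag{11}
$$

*Let $g_0$ be a density with $g_0\ge n^{-C}e^{-V}$, where $V:\mathbb R^d\to[0,\infty]$. Put $\bar g=g/\int g$ and $g_*=(1-1/n)\bar g+g_0/n$. Then, with probability $1-O(n^{-2})$,*

$$
\sum_{i\le n}\log\frac f{g_*}(X_i)\le Cu_n+\sum_{i\le n}V(X_i).
$$

*Proof.* We have $d_H(g,\bar g)=|(\int g)^{1/2}-1|\le d_H(f,g)$. So $d_H(f,\bar g)\le C\epsilon_n$, and the set $\Gamma=\{f>0,\ \bar g\ge f/8\}$ satisfies $P_f(\Gamma^c)\le C\epsilon_n^2/\log n$. For a large constant $C'$,

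$$
\log(f/g_*)\le 2/n+V+Y,\qquad Y=1_\Gamma\log(f/\bar g)+C'(\log n)1_{\Gamma^c}.
$$

For $t\ge1/8$, both $t-1-\log t$ and $\log^2t$ are at most $C(\sqrt t-1)^2$. Also,

$$
\int_\Gamma(f-\bar g)=\int_{\Gamma^c}(\bar g-f)\le\int_{\{f=0\}}\bar g\le d_H^2(f,\bar g).
$$

It follows that $E_fY\le C\epsilon_n^2$, $E_fY^2\le C\epsilon_n^2\log n$ and $Y\le C\log n$. By the one-sided Bernstein inequality, $\sum_i\{Y(X_i)-E_fY\}>u_n$ has probability at most $e^{-cu_n/\log n}$. ∎

**Lemma 3.** *Let $g_*=\sum_{j\le N}w_j\phi_{\sigma_j}(\cdot-z_j)$, where $w_j\ge0$, $\sum_j w_j=1$, and $N,|z_j|,\sigma_j,1/\sigma_j\le n^C$. Then*

$$
\Pi\{p\ge e^{-(d+3)/n}g_*\text{ on }\mathbb R^d\}\ge e^{-CH},
$$

*in each of the following cases:*

- *the location–scale prior, with $H=N\log n$;*
- *the location prior, when all $\sigma_j$ equal some $\sigma\le1/2$, with $H=\sum_{j}(\log n+|z_j|^\rho)+\sigma^{-\kappa}$.*

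*Proof.* Suppose that

$$
|z'-z_j|\le\sigma_j/n,\qquad(1+1/n)\sigma_j^2I\preceq\Sigma\preceq(1+1/n)^2\sigma_j^2I. \tag{12}
$$

The inequality $|x-z'|^2\le(1+1/n)(|x-z_j|^2+n|z'-z_j|^2)$ then gives $\phi_\Sigma(x-z')\ge e^{-(d+1)/n}\phi_{\sigma_j}(x-z_j)$ for all $x$. By the assumptions on the priors, with probability at least $e^{-CH}$ the $j$th stick-breaking component satisfies (12) for every $j\le N$.

It remains to require, independently, that $\pi_j\ge(1-1/n)w_j$ for $j\le N$. The map $(V_j)_{j\le N}\mapsto(\pi_j)_{j\le N}$ has Jacobian at most 1. So $(\pi_j)_{j\le N}$ has density at least $\theta^N(1-\sum_{j\le N}\pi_j)^\theta$. The box

$$
0\le\pi_j-(1-1/n)w_j\le1/(2nN)\qquad(j\le N)
$$

therefore has probability at least $\theta^N(2n)^{-\theta}(2nN)^{-N}\ge e^{-CN\log n}$. ∎

Lemma 3 gives $I_n\ge e^{-d-3-CH}\prod_i(g_*/f)(X_i)$. So if the mixture $g_*$ of Lemma 2 satisfies the hypotheses of Lemma 3 with $H\le Cu_n$, then for a suitable $C_0$,

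$$
\zeta_n\le O(n^{-2})+P_f\Big\{\sum_iV(X_i)>u_n\Big\}. \tag{13}
$$

### 4.2 The sieve

We modify the stick-breaking sieve of [11]. Instead of bounding each component separately, we bound the *sum* of their logarithmic sizes. This allows base measures with polynomial tails, including at small scales. A related summation over shells appears in [3].

**Lemma 4.** *For either prior and any $C_0$, there is $C_*$ such that, for every density $f$,*

$$
E_f\Pi\{d_H(p,f)>C_*\epsilon_n\mid X^n\}\le\zeta_n+3e^{-u_n}.
$$

*Proof.* Let $A$ be a large constant and put $N=\lceil Au_n/\log n\rceil$. Define

$$
L_j=\begin{cases}\lceil\log(2+|Z_j|+\|\Sigma_j\|+\|\Sigma_j^{-1}\|)\rceil&\text{for the location–scale prior},\\ \lceil\log(2+|Z_j|)\rceil&\text{for the location prior}.\end{cases}
$$

Let $\mathcal F_n$ be the set of mixtures with $\sum_{j>N}\pi_j<1/n$ and $\sum_{j\le N}L_j\le Au_n$. For the location prior, require also that $\|\Sigma\|\le e^{Au_n}$ and $\|\Sigma^{-1}\|\le n^{A}$.

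The $L_j$ are i.i.d. with a finite exponential moment, so $\Pr(\sum_{j\le N}L_j>Au_n)\le C^Ne^{-cAu_n}$. By (8), $\Pr(\sum_{j>N}\pi_j\ge1/n)\le e^{-cAu_n}$. Together with the tail bounds on $G$, these give $\Pi(\mathcal F_n^c)\le e^{-(C_0+1)u_n}$ once $A$ is large. Fix such an $A$.

If $\|\Sigma^{-1}\|,\|\Sigma'^{-1}\|\le T$ with $T\ge1$, then differentiating along the segment between the two parameters gives

$$
\|\phi_\Sigma(\cdot-z)-\phi_{\Sigma'}(\cdot-z')\|_1\le CT(|z-z'|+\|\Sigma-\Sigma'\|).
$$

We use this to discretise $\mathcal F_n$ to $L_1$ accuracy $C/n$, counting the choices as follows.

- There are at most $2^{Au_n}$ possible vectors $(L_1,\dots,L_N)$ of positive integers.
- Given $L_j$, the parameter of the $j$th component needs at most $e^{C(L_j+\log n)}$ values.
- For the location prior, the common matrix Σ needs at most $e^{Cu_n}$ values.
- The first $N$ weights, rounded to multiples of $1/(nN)$, take at most $(nN+1)^N$ values.

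The product is at most $e^{C_1u_n}$. Since $d_H^2\le\|\cdot\|_1$, the sieve is a union of at most $e^{C_1u_n}$ sets of Hellinger diameter at most $\epsilon_n$.

The Le Cam–Birgé theorem [6, Appendix D] states that, for any densities $f$ and $p_1$, there is a test of $f$ against $\{p:d_H(p,p_1)<d_H(f,p_1)/2\}$ with both error probabilities at most $e^{-cnd_H^2(f,p_1)}$. Let $C_*\ge 4$. In each covering set that meets $\{p:d_H(p,f)>C_*\epsilon_n\}$, choose $p_1$ in the intersection. Let φ be the maximum of the corresponding tests.

Then $E_f\varphi\le e^{(C_1-cC_*^2)u_n}$. Also $E_p(1-\varphi)\le e^{-cC_*^2u_n}$ for every $p\in\mathcal F_n$ with $d_H(p,f)>C_*\epsilon_n$. Apply (10) with $C_*$ large. ∎

## 5. Proofs of the upper bounds

In each proof, $h=\epsilon_n^{1/\beta}$. By (13) and Lemma 4, it suffices to find finite mixtures $g$ and $g_0$ such that (11) holds, $H\le Cu_n$, and $\sum_iV(X_i)\le u_n$ with probability tending to one. This also establishes (9).

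### Proof of Theorem 1(a)

Take $R=(3B\log n)^{1/\tau}$, so that $P_f(|X|>R)\le Bn^{-3}$. The function $g$ of Lemma 1 satisfies (11), because $h^\gamma\log n\to0$.

Let $g_0$ be the equally weighted mixture of the $\phi_\sigma(\cdot-z)$ over an $h$-net of $\{|x|\le R\}$ with at most $C(R/h)^d$ points. Since $\sigma\ge h$, we have $g_0\ge n^{-C}$ on this ball. Take $V=0$ on the ball and $V=\infty$ outside it. Then $\sum_iV(X_i)=0$ with probability $1-O(n^{-2})$.

Finally, $H\le C(R/h)^d(\log n+R^\rho)+\sigma^{-\kappa}\le C\Phi(\epsilon_n)$, where

$$
\Phi(\delta)=\delta^{-d/\beta}\{\log(1/\delta)\}^{\nu}+\delta^{-\kappa/\beta}\{\log(1/\delta)\}^{-\kappa/2}. \tag{14}
$$

The first term dominates if $\kappa\le d$, and the second if $\kappa>d$. In both cases $\Phi(\epsilon_n)\asymp u_n$. ∎

### Proof of Theorem 2(a)

Take $R=(\epsilon_n^{-2}\log n)^{1/\mu}$, so that $P_f(|X|>R)\le B\epsilon_n^2/\log n$. Again Lemma 1 gives a function $g$ satisfying (11).

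Many observations may now lie outside the ball, and we cover them by a net that becomes coarser with distance. Choose $b$ with $1+\rho/d<b<\mu/2$. For each $j\ge0$ with $2^{jb}h\le2^jR$, take a $2^{jb}h$-net of $\{|x|\le2^jR\}$ with at most $C(R/h)^d2^{-jd(b-1)}$ points. Let $Z_0$ be the union of these nets together with the origin.

All points of $Z_0$ have norm at most $n^C$. Since $d(b-1)>\rho$,

$$
\sum_{z\in Z_0}(\log n+|z|^\rho)\le C(R/h)^d(\log n+R^\rho).
$$

Given $x$, let $j\ge0$ be minimal with $|x|\le2^jR$. Then $\operatorname{dist}(x,Z_0)\le2^{jb}h$: use the $j$th net if it was constructed, and the origin otherwise. So the equally weighted mixture $g_0$ of the $\phi_\sigma(\cdot-z)$, $z\in Z_0$, satisfies $g_0\ge n^{-C}e^{-V}$ with

$$
V(x)=C(|x|/R)^{2b}\,1\{|x|>R\}.
$$

As $2b<\mu$, we have $E_fV\le CR^{-\mu}$. Markov's inequality gives $P_f\{\sum_iV(X_i)>u_n\}\le C/\log n$. Finally,

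$$
H\le Ch^{-d}R^{d+\rho}\log n+h^{-\kappa}\le C\epsilon_n^{-D/\beta}(\log n)^{1+(d+\rho)/\mu}=Cu_n.\qquad∎
$$

### Proof of Theorem 3

We split $f$ into dyadic shells, and use a resolution that grows slightly faster than the radius of the shell.

**The decomposition.** Fix an integer $k\ge q$. Let $\psi\ge0$ be smooth, positive on $(1/2,2)$ and zero elsewhere. For $j\ge0$ put

$$
\psi_j(x)=\psi(2^{-j}\langle x\rangle)\Big\{\sum_{i\ge0}\psi(2^{-i}\langle x\rangle)^k\Big\}^{-1/k},\qquad f_j=\psi_j^kf.
$$

Then $\sum_jf_j=f$, and $f_j$ vanishes outside $\{2^{j-1}\le\langle x\rangle\le2^{j+1}\}$.

The derivatives of $\psi_j$ of each order are bounded uniformly in $j$. By Taylor's formula, $\psi_j$ has envelope $C/\psi_j$. By the product rule, $f_j$ has envelope $M_j=CM/\psi_j$. Since $k\ge q$ and $\psi_j\le1$,

$$
\int f_jM_j^q\le C\int_{\langle x\rangle\ge2^{j-1}}fM^q\le C2^{-jq}. \tag{15}
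$$

**Approximation of the shells.** Choose $a\in(2\beta/q,1)$ and $b\in(1,1/a)$, so that $2\beta b<q$. For each $j$ with $2^j\le h^{-a}$, put $h_j=2^{jb}h$. Then $h\le h_j\le h^{1-ab}$.

Apply Lemma 1 to $2^{jq}f_j$, with resolution $h_j$, radius $2^{j+1}$ and $A=1/(1-ab)$. By (15), its constants do not depend on $j$. Dividing by $2^{jq}$, we obtain a set $E_j$ and a mixture $g_j$ with at most $C(2^j/h_j)^d$ components, such that

$$
g_j\ge\tfrac12f_j1_{E_j},\qquad d_H^2(f_j,g_j)\le C2^{-jq}h_j^{2\beta},\qquad\int_{E_j^c}f_j\le C2^{-jq}h_j^{2\beta+\gamma}.
$$

For the remaining $j$, put $g_j=0$ and $E_j=\emptyset$. By (15), the corresponding $f_j$ have total mass at most $Ch^{aq}$.

**Summation.** Let $g=\sum_jg_j$. The triangle inequality in $\ell_2$ shows that $d_H^2$ is subadditive. Hence

$$
d_H^2(f,g)\le Ch^{2\beta}\sum_j2^{-j(q-2\beta b)}+Ch^{aq}\le Ch^{2\beta}.
$$

On $\{g<f/4\}$ we have $\sum_jf_j1_{E_j}<f/2$, and so $f\le2\sum_jf_j1_{E_j^c}$. Therefore

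$$
P_f(g<f/4)\le Ch^{2\beta+\gamma(1-ab)}+Ch^{aq}=o(\epsilon_n^2/\log n).
$$

Thus (11) holds. The number of components of $g$ is at most $Ch^{-d}\sum_j2^{-jd(b-1)}\le Ch^{-d}$. Their centres, scales and inverse scales are all at most $n^C$.

As the auxiliary density in Lemma 2, take $\phi_R$ with $R=n^{3/q}$. Let $V=0$ on $\{|x|\le R\}$ and $V=\infty$ elsewhere. Since $E_f|X|^q\le B$, all observations lie in this ball with probability $1-O(n^{-2})$. Finally, $H\le Ch^{-d}\log n=Cu_n$. ∎

## 6. Proofs of the lower bounds

In this section Π is the location prior and (R) holds. Taking $\varphi=0$ in (10) gives

$$
\Pi(\mathcal A_n)\le e^{-(C_0+1)u_n}\quad\Longrightarrow\quad E_f\Pi(\mathcal A_n\mid X^n)\le\zeta_n+e^{-u_n}\to0, \tag{16}
$$

uniformly over the class. Castillo [4] used this principle for Gaussian process priors. We show that a mixture close to a rough density must have both a small covariance and many atoms, and that each of these is unlikely under the prior.

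### 6.1 Rough densities force a small covariance

Let $\omega(x)=e^{-\langle x\rangle^\tau}$ for Theorem 1, and $\omega(x)=\langle x\rangle^{-d-\mu}$ for Theorem 2. For $J\subset\{1,2,\dots\}$ put

$$
\Psi_J(x)=\frac{2^\beta-1}{2d}\sum_{j\in J}\sum_{i=1}^d2^{-j\beta}\cos(2^jx_i),\qquad f_J=\frac{\omega\,(1+\Psi_J)}{\int\omega\,(1+\Psi_J)}.
$$

Then $|\Psi_J|\le1/2$. If β is not an integer, we take $J=\{1,2,\dots\}$, so that $\Psi_J$ is a classical β-Hölder Weierstrass function. If β is an integer, $J$ will be a singleton.

In both cases the derivatives of $\Psi_J$ up to order $m$ are bounded, and those of order $m$ are $(\beta-m)$-Hölder, uniformly in $J$. So $1+\Psi_J$ has a constant envelope. The function ω has envelope $C\langle x\rangle^\tau$ for Theorem 1, and a constant envelope for Theorem 2. By the product rule, $f_J$ lies in $\mathcal E_\tau$ or $\mathcal P_\mu$ respectively, once $B$ is large.

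All derivatives of ω are integrable, so $\widehat\omega$ decays faster than any power. Expand $\widehat f_J(2^je_i)$ for $j\in J$. One term is a fixed multiple of $2^{-j\beta}\widehat\omega(0)$. All the others evaluate $\widehat\omega$ at points of norm at least $2^{j-1}$, with summable coefficients. Hence

$$
|\widehat f_J(2^je_i)|\ge c_2\,2^{-j\beta}\qquad(i\le d,\ j\in J\text{ large}).
$$

For small $\delta>0$, let $j$ be the largest integer with $c_22^{-j\beta}\ge2\delta$. If β is an integer, take $J=\{j\}$. Write $f=f_J$ and $\ell=\log(1/\delta)$.

Suppose that $p=F*\phi_\Sigma$ satisfies $\|p-f\|_1\le\delta$. Then $e^{-4^j\Sigma_{ii}/2}\ge|\widehat p(2^je_i)|\ge\delta$ for every $i$. Therefore

$$
\operatorname{tr}\Sigma\le s^2,\qquad\text{where } s^2:=C_2\,\delta^{2/\beta}\ell . \tag{17}
$$

By (R), this event has prior probability at most $Ce^{-cs^{-\kappa}}$.

### 6.2 The cost of many atoms

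For $R\ge1$ let $Q=[R,3R]^d$. Consider the event

$$
F(Q\setminus S)\ge t\quad\text{for every set $S$ of at most $N$ points}. \tag{18}
$$

Apply (8) to the Dirichlet process $F(\cdot\cap Q)/F(Q)$, whose parameter has total mass $\theta\alpha(Q)$, and take $S$ to be its first $N$ atoms. By (R), the probability of (18) is at most

$$
\Big\{\frac{Ce^{-cR^\rho}\log(1/t)}{N}\Big\}^N. \tag{19}
$$

### 6.3 Proof of Theorem 1(b)

The next lemma shows that the number of atoms used in Theorem 1(a) has the right order. Its dimension count is related to the trigonometric moment matrix argument of Ma, Wu and Yang [8], who treat univariate mixtures with a fixed variance.

**Lemma 5.** *Let $\omega(x)=e^{-\langle x\rangle^\tau}$. There are $R\asymp\ell^{1/\tau}$ and $N\asymp R^d\delta^{-d/\beta}$ such that, for small δ, the inequality $\|F*\phi_\Sigma-f\|_1\le\delta$ implies (18) with $t=\delta$.*

*Proof.* Put $\eta=\beta_1/(4\beta)\le1/4$. Take $R=c_3\ell^{1/\tau}$, with $c_3$ so small that $f\ge c\delta^\eta$ on $Q$. Define Ω by $s^2\Omega^2/2=\eta\ell$, so that $\Omega\asymp\delta^{-1/\beta}$. Put

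$$
k_0=\Big\lfloor\frac{R\Omega}{2\pi\sqrt d}\Big\rfloor,\qquad N=\lfloor k_0^d/2\rfloor .
$$

Let $S$ be a set of at most $N$ points.

**A polynomial vanishing on $S$.** The functions $e^{2\pi ik\cdot x/R}$, $k\in\{0,\dots,k_0-1\}^d$, are orthonormal for the uniform probability on $[0,R]^d$. Within their span, the subspace of functions vanishing on $S$ has dimension at least $k_0^d/2$. Let $(P_l)$ be an orthonormal basis of this subspace, and put

$$
v=k_0^{-d}\sum_l|P_l|^2 .
$$

Then $v$ vanishes on $S$, its mean over a period is at least $1/2$, and its frequencies have norm at most Ω. Completing $(P_l)$ to an orthonormal basis of the whole span shows that $0\le v\le1$.

**Deconvolving it.** Let $\tilde v=\exp(-\tfrac12\nabla^{\mathsf T}\Sigma\nabla)v$. This is a real trigonometric polynomial with the same mean as $v$, and $\tilde v*\phi_\Sigma=v$. By Bernstein's inequality for band-limited functions, a unit directional derivative multiplies the supremum norm by at most Ω. Diagonalising Σ, summing the exponential series and using (17), we get

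$$
\|\tilde v\|_\infty\le e^{\Omega^2\operatorname{tr}\Sigma/2}\le\delta^{-\eta}.
$$

**Localising to $Q$.** Let $\Lambda(x)=\prod_i(1-|x_i-2R|/R)_+$. This function is supported on $Q$, and its translates by $R\mathbb Z^d$ sum to 1. Hence $\int\Lambda\tilde v\ge R^d/2$.

Put $\chi=\Lambda/f$. Both Λ and $f$ are $\beta_1$-Hölder with bounded constants, and $f\ge c\delta^\eta$ on the support of Λ. Therefore

$$
0\le\chi\le C\delta^{-\eta}1_Q,\qquad|\chi(x)-\chi(y)|\le C\delta^{-2\eta}|x-y|^{\beta_1}.
$$

Let $p=F*\phi_\Sigma$ and $Y\sim N(0,\Sigma)$. By (17), $E|Y|^{\beta_1}\le s^{\beta_1}$. Consequently,

$$
\begin{aligned}
\frac{R^d}2\le\int\chi\tilde vf
&\le\int\chi\tilde v\,p+C\delta^{1-2\eta}\\
&=\int E\{\chi(z+Y)\tilde v(z+Y)\}\,dF(z)+C\delta^{1-2\eta}\\
&\le\int\chi v\,dF+C\delta^{-3\eta}s^{\beta_1}+C\delta^{1-2\eta}.
\end{aligned}
$$

Since $s^{\beta_1}\asymp\delta^{4\eta}\ell^{\beta_1/2}$, the last two terms tend to zero. Also $\int\chi v\,dF\le C\delta^{-\eta}F(Q\setminus S)$. So $F(Q\setminus S)\ge c\delta^\eta R^d\ge\delta$. ∎

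For these $R$, $N$ and $t$, the bound (19) is at most

$$
\exp\{-cN(\ell+R^\rho)\}\le\exp(-c\,\delta^{-d/\beta}\ell^\nu).
$$

Combining this with the bound on the probability of (17) gives

$$
\Pi(\|p-f\|_1\le\delta)\le e^{-c\Phi(\delta)},
$$

with Φ as in (14).

Take $\delta=a\epsilon_n$ for a constant $a\in(0,1)$. For large $n$, we have $\Phi(a\epsilon_n)\ge c\,a^{-\min(d,\kappa)/\beta}u_n$, with $c$ independent of $a$. If $a$ is small enough, (16) applies and proves Theorem 1(b). ∎

### 6.4 Proof of Theorem 2(b)

Take $\delta=\epsilon_n(\log n)^{-T}$. By Theorem 2(a), it suffices to show that the posterior mass of

$$
\mathcal A_n=\{p:\ \|p-f\|_1\le\delta,\ d_H(p,f)\le C_*\epsilon_n\}
$$

tends to zero. On this set (17) holds. Put

$$
R=(\epsilon_n^2\log n)^{-1/\mu},\qquad r=s\log n,\qquad N=\lfloor c_4(R/r)^d\rfloor .
$$

Here $c_4$ is so small that $N$ balls of radius $r$ cover at most half the volume of $Q'=[3R/2,5R/2]^d$.

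We claim that (18) holds on $\mathcal A_n$ with $t=1/n$. Suppose instead that $F(Q\setminus S)<1/n$ for some set $S$ of at most $N$ points. Let $U=\{x\in Q':\operatorname{dist}(x,S)>r\}$. Then

$$
P_f(U)\ge cR^{-\mu}=c\epsilon_n^2\log n.
$$

Every point of $S\cup Q^c$ is at distance at least $r$ from $U$. Hence, by (17),

$$
P_p(U)\le F(Q\setminus S)+\Pr\{|N(0,\Sigma)|\ge s\log n\}\le2/n .
$$

Thus $d_H(p,f)\ge P_f(U)^{1/2}-P_p(U)^{1/2}>C_*\epsilon_n$ for large $n$. This contradiction proves the claim.

Since $N\ge n^c$, the bounds (17) and (19) give $\Pi(\mathcal A_n)\le\exp\{-c\max(NR^\rho,s^{-\kappa})\}$. Moreover,

$$
\begin{aligned}
NR^\rho&\asymp\epsilon_n^{-d/\beta-2(d+\rho)/\mu}\,(\log n)^{Td/\beta-3d/2-(d+\rho)/\mu},\\
s^{-\kappa}&\asymp\epsilon_n^{-\kappa/\beta}\,(\log n)^{T\kappa/\beta-\kappa/2}.
\end{aligned}
$$

Recall that $u_n=\epsilon_n^{-D/\beta}(\log n)^{1+(d+\rho)/\mu}$. For large $T$, therefore, $\max(NR^\rho,s^{-\kappa})/u_n\to\infty$, and (16) completes the proof. ∎

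## 7. Two remarks on the hypotheses

**Remark 1 (the tail of the base measure matters).** The statement of [11, Theorem 1] asks only that the base density be positive. Its proof uses a lower bound of order $n^{-C}$ on the base mass of cells at distance of order $(\log n)^{1/\tau}$. This corresponds to $\rho\le\tau$.

Some such restriction is necessary. Take $\tau\le2$ and a non-integer β, and let $f$ be the density of Section 6.1 with $\omega=e^{-\langle x\rangle^\tau}$. For every small $\eta>0$, each derivative of ω is $O(\omega^{1-\eta})$, and

$$
\omega(x+y)^{1-\eta}\le C\omega(x)^{1-2\eta}e^{C|y|^2}.
$$

So $f$ satisfies all the hypotheses of [11, Theorem 1], with $L=C\omega^{1-2\eta}$. For a Gaussian base measure and an inverse-Wishart covariance with $d\ge2$, Theorem 1(b) shows that the logarithmic exponent in (1) is too small when $2/\tau>1+d+d/\beta$. Theorem 1 gives the correct exponent for every τ.

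**Remark 2 (the threshold $2\beta$ is optimal).** Theorem 3 fails, for every prior, if $\mathcal W$ is defined with $0<q<2\beta$ and $B$ large. To see this, take $q<\mu<2\beta$ and $R=n^{1/(\mu+d)}$. Start from the density proportional to $\langle x\rangle^{-d-\mu}$. In each of $\asymp R^d$ disjoint unit cubes at distance $\asymp R$ from the origin, add or subtract a fixed smooth mean-zero bump of height $c/n$.

All the resulting densities have a common constant envelope and bounded $q$th moments. Changing one sign changes the density by $\asymp1/n$ in squared Hellinger distance. Assouad's lemma gives the minimax lower bound $(R^d/n)^{1/2}=n^{-\mu/(2\mu+2d)}$, which exceeds $n^{-\beta/(2\beta+d)}$ by a power of $n$.

## References

1. C. Berenfeld, P. Rosa and J. Rousseau. Estimating a density near an unknown manifold: a Bayesian nonparametric approach. arXiv:2205.15717.
2. N. Bochkina and J. Rousseau. Adaptive density estimation based on a mixture of Gammas. arXiv:1605.08467.
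3. A. Canale and P. De Blasi. Posterior asymptotics of nonparametric location-scale mixtures for multivariate density estimation. *Bernoulli* 23 (2017), 379–404.
4. I. Castillo. Lower bounds for posterior rates with Gaussian process priors. *Electron. J. Stat.* 2 (2008), 1281–1299.
5. S. Ghosal, J. K. Ghosh and A. W. van der Vaart. Convergence rates of posterior distributions. *Ann. Statist.* 28 (2000), 500–531.
6. S. Ghosal and A. W. van der Vaart. *Fundamentals of Nonparametric Bayesian Inference*. Cambridge University Press, 2017.
7. W. Kruijer, J. Rousseau and A. W. van der Vaart. Adaptive Bayesian density estimation with location-scale mixtures. *Electron. J. Stat.* 4 (2010), 1225–1257.
8. Y. Ma, Y. Wu and P. Yang. On the best approximation by finite Gaussian mixtures. arXiv:2404.08913.
9. Z. Naulet and J. Rousseau. Tails assumptions and posterior concentration rates for mixtures of Gaussians. arXiv:1608.06536.
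10. C. Scricciolo. Adaptive Bayesian density estimation in $L^p$-metrics with Pitman–Yor or normalized inverse-Gaussian process kernel mixtures. *Bayesian Anal.* 9 (2014), 475–520.
11. W. Shen, S. T. Tokdar and S. Ghosal. Adaptive Bayesian multivariate density estimation with Dirichlet mixtures. *Biometrika* 100 (2013), 623–640. Statements are quoted from arXiv:1109.6406.
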